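\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prob}[thm]{Problem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Q}{\mathbf Q}
\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\cK}{\mathcal K}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\NE}{\overline{\mathrm{NE}}}
\newcommand{\NS}{\mathrm{NS}}
\newcommand{\Alb}{\mathrm{Alb}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dto}{\dashrightarrow}
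\newcommand{\eps}{\varepsilon}

\title[Rational classes in the dual K\"ahler cone]{Rational classes in the dual K\"ahler cone and curves on compact K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every rational class in the closed dual K\"ahler cone of a compact K\"ahler manifold is a limit of classes of effective $1$-cycles. In particular, such a class is algebraic, and the manifold contains a curve if and only if this cone has a non-zero rational point. This extends Lin's results on the Oguiso--Peternell problem from the interior of the cone to the whole cone. The proof combines recent results of the K\"ahler minimal model program with a study of normal functions and their torsion loci.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Rational points of the dual K\"ahler cone}

Let $\cK(X)$ be the K\"ahler cone of an $n$-dimensional compact K\"ahler manifold $X$. We identify $H^{2n-2}(X,\R)$ with $H_2(X,\R)$. By the work of Demailly and P\u aun, the closed dual cone $\cK(X)^\vee\subset H^{n-1,n-1}(X,\R)$ is the set of classes of closed positive currents of bidimension $(1,1)$; see \cite{DP} and \cite[Theorem 2.1]{BDPP}. It contains the closed convex cone $\NE(X)$ spanned by the curves of $X$.

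Looking for a dual form of Kodaira's embedding theorem, Oguiso and Peternell \cite{OP} asked how algebraic $X$ must be when the interior of $\cK(X)^\vee$ has a rational point. A surface with this property is projective, as shown by Huybrechts \cite{Huy} and by Oguiso and Peternell. In arbitrary dimension, Lin proved that the Albanese torus of $X$ is projective \cite[Theorem 1.4]{Lin}. He also proved that $X$ is projective if $c_1(X)=0$, and that $a(X)\ge2$ if $X$ is a threefold \cite[Theorems 1.6, 1.8 and Remark 1.9]{Lin}.

These results do not apply to classes on the boundary, such as the fiber class of a non-algebraic elliptic surface. We consider the problem on the whole cone.

\begin{prob}\label{prob}
Does every rational class $\alpha\in\cK(X)^\vee$ come from curves in $X$?
\end{prob}

For projective $X$, the Lefschetz theorems and Kleiman's criterion give $\alpha\in\NE(X)$. On K\"ahler manifolds, the Hodge conjecture for $1$-cycles already fails for two-dimensional tori. So it is not clear that a non-zero $\alpha$ forces $X$ to contain even one curve.

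\subsection{Main results}

We answer Problem~\ref{prob} in every dimension.

\begin{thm}\label{main}
Let $X$ be a compact K\"ahler manifold. Then
$$\cK(X)^\vee\cap H_2(X,\Q)=\NE(X)\cap H_2(X,\Q).$$
If this set meets the interior of $\cK(X)^\vee$, then $X$ is projective.
\end{thm}

The equality is our main result. The second assertion is a by-product of its proof, and contains the theorems of Lin quoted above.

\begin{cor}\label{cor}
Let $X$ be a compact K\"ahler manifold.
\begin{enumerate}
\item[(i)] Every rational class represented by a closed positive current of bidimension $(1,1)$ is a $\Q$-linear combination of classes of curves.
\item[(ii)] $X$ contains a curve if and only if $\cK(X)^\vee$ contains a non-zero rational class.
\item[(iii)] The dimension of the abelian subvariety of $\Alb(X)$ generated by the Jacobians of the curves in $X$ is the maximal rank of the Hermitian forms $a\mapsto\alpha\cdot(\sqrt{-1}\,a\wedge\bar a)$ on $H^{1,0}(X)$, where $\alpha$ runs through the rational points of $\cK(X)^\vee$.
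\end{enumerate}
\end{cor}

For an interior point $\alpha$ the form in (iii) is definite, so (iii) refines Lin's theorem on the Albanese torus.

The closure in the definition of $\NE(X)$ is needed, as Mumford's ruled surface shows. Moreover, rational classes cannot be replaced by real combinations of rational Hodge classes, in contrast with the projective case; see Proposition~\ref{example}.

\begin{rem}
The construction of models in Proposition~\ref{models} uses the minimal model program and abundance for K\"ahler varieties, which are at present available as preprints. The three statements we need are collected in Theorem~\ref{inputs} and are used nowhere else. Theorem~\ref{main} is therefore independent of them whenever the conclusion of Proposition~\ref{models} is known directly. This is the case if $X$ has maximal Albanese dimension, or if the general fiber of its algebraic reduction is projective.
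\end{rem}

\subsection{Outline of the proof of Theorem~\ref{main}}

After a generically finite cover, the non-algebraic part of $X$ is built from symplectic varieties and from two kinds of fibrations over projective manifolds. On each piece we use the rationality of $\alpha$ to construct a nef class which is orthogonal to $\alpha$ and vanishes only on Moishezon subvarieties. Let $\beta$ be the sum of these classes. We show that the face $\cK(X)^\vee\cap\beta^\perp$ is generated by the subvarieties on which $\beta$ vanishes.

If it were not, there would be a subvariety $Y$ carrying a current in this face which is neither concentrated on a smaller subvariety nor tangent to a fibration. The Ax--Schanuel theorem then implies that, on a cover of $Y$, the class $\beta$ comes from a section of a torus bundle whose Betti map is generically a submersion. The torsion loci of this section are Moishezon. There are enough of them to reach a contradiction through Popovici's bigness criterion.

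The use of Betti maps to produce torsion loci is in the spirit of Andr\'e--Corvaja--Zannier \cite{ACZ}, and the rank formula we need is due to Gao \cite{Gao} and Gao--Zhang \cite{GZ}. For a projective variety and a semiample $\beta$, the corresponding face of the cone of curves was described by Debarre--Jiang--Voisin \cite{DJV}.

\subsection{Organization of the article}

Section~\ref{s-prelim} contains preliminaries and the construction of models. Section~\ref{s-covers} concerns positive currents, and Section~\ref{s-nf} normal functions. The class $\beta$ is constructed in Sections~\ref{s-tori} and~\ref{s-proj}. We prove the main results in Section~\ref{s-proof} and discuss real classes in Section~\ref{s-real}.

\section{Preliminaries}\label{s-prelim}

\subsection{Convention and terminology}

Manifolds are connected, and varieties and subvarieties are irreducible. A \emph{fibration} is a proper surjective morphism with connected fibers. A \emph{cover} is a generically finite surjective morphism from a compact K\"ahler manifold. Desingularizations of varieties in the Fujiki class $\mathcal C$ are chosen to be K\"ahler.

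A class \emph{vanishes}, or is \emph{nef}, on a subvariety if its pullback to a desingularization has this property. Pullback by a surjection of compact K\"ahler manifolds is injective. Hence a class which vanishes on a subvariety $F$ pulls back to zero on every compact K\"ahler manifold mapping into $F$. Conversely, it vanishes on $F$ if it pulls back to zero on one mapping onto $F$.

\subsection{Moishezon varieties}

Subvarieties and images of Moishezon varieties are Moishezon. By Campana's criterion \cite{Ca1}, a variety in the class $\mathcal C$ is Moishezon if two general points of it lie on a connected curve.

We say that a morphism of compact varieties \emph{has property} (M) if every subvariety with Moishezon image is Moishezon. This property is stable under composition. It holds for projective morphisms. By Hironaka's Chow lemma, it also holds for morphisms which are generically finite onto their image.

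\subsection{Variations of Hodge structures}

A \emph{variation} is a variation of $\Q$-Hodge structures with a flat lattice and a flat \emph{real} polarization $\psi$. It is \emph{polarizable} if it also admits a rational polarization. The base is either a compact K\"ahler manifold or a smooth quasi-projective variety.

We use the following results of Deligne, Griffiths and Schmid. The underlying local system is semisimple, and its isotypic components are subvariations. The flat homomorphisms between two variations form a Hodge structure. A variation extends across a divisor if its local system does.

A \emph{semi-polarization} of a $\Q$-Hodge structure is a rational bilinear form satisfying the Hodge--Riemann relations with weak inequalities. Its kernel is a Hodge substructure with polarizable quotient. The signs of the cup product pairings below are normalized accordingly.

\begin{lem}\label{vhs}
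\begin{enumerate}
\item[(i)] The local system of any variation also underlies a polarizable variation with the same Hodge numbers.
\item[(ii)] Let $W$ be a variation of type $(1,0),(0,1)$ on the complement $B^\circ$ of a normal crossing divisor in a projective manifold $B$, with unipotent local monodromies. Then $W=W'\oplus W''$, where $W'$ extends to $B$ and $(W'')^{1,0}$ contains no non-zero flat subbundle. Moreover, $W''$ is polarizable.
\end{enumerate}
\end{lem}

For (i) in weight one, compare \cite{Cl}.

\begin{proof}
(i) Choose a flat rational form $\psi'$ close to $\psi$ and with the same symmetry. Then $\psi'=\psi(a\,\cdot,\cdot)$ with $a$ flat, self-adjoint and close to $1$. For $r=\sqrt a$ we have $\psi'=\psi(r\,\cdot,r\,\cdot)$, so $\psi'$ polarizes the Hodge filtration $r^{-1}F^\bullet$.

(ii) Let $W'$ be the part fixed by $\ker(\pi_1(B^\circ)\to\pi_1(B))$, and let $W''$ be the sum of the other isotypic components. A flat subbundle of $(W'')^{1,0}$ is unitary, so its unipotent local monodromies are trivial, and it is zero.

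A flat section of $\bigwedge^2W''$ of type $(2,0)$ is a flat map from $(W'')^*$ to $(W'')^{1,0}$, hence is zero. Thus all flat sections of $\bigwedge^2W''$ have type $(1,1)$, and $\psi$ can be approximated on $W''$ by rational polarizations.
\end{proof}

\subsection{Models of compact K\"ahler manifolds}

We need the following recent results.

\begin{thm}\label{inputs}
\begin{enumerate}
\item[(i)] A non-uniruled compact K\"ahler manifold is bimeromorphic to a normal compact K\"ahler variety with canonical singularities and semiample canonical class.
\end{enumerate}
Let $S$ be a normal compact K\"ahler variety with canonical singularities and trivial canonical class.
\begin{enumerate}
\item[(ii)] Every nef and big $(1,1)$-class on $S$ is the pullback of a K\"ahler class under a bimeromorphic morphism onto a normal compact K\"ahler variety.
\item[(iii)] The pullback of a nef line bundle on $S$ to a suitable desingularization has the same real Chern class as a semiample $\Q$-line bundle.
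\end{enumerate}
\end{thm}

Statement (i) combines Ou's characterization of uniruledness \cite{Ou} with the existence of good minimal models \cite[Corollary 1.2]{HW}; see also \cite{OA1,HL}. Statement (ii) is a case of the transcendental base-point-free theorem of Hacon and Xie \cite{HX}.

For (iii), let $L$ be the pullback of the line bundle to a desingularization $\tilde S$. By \cite[Theorem 1.2]{OA2}, on some modification of $\tilde S$ the positive part of the divisorial Zariski decomposition of $K_{\tilde S}+L$ is numerically semiample. This positive part is the pullback of $L$, because $K_{\tilde S}$ is effective and exceptional over $S$.

We consider three types of compact K\"ahler manifolds $M$. In the first two, $B$ is a projective manifold.
\begin{enumerate}
\item[(a)] $M$ is a desingularization of a subvariety $Z\subset M_0\times B$, where $M_0$ is a compact K\"ahler manifold and $Z\to B$ is flat, with a projective manifold as general fiber.
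\item[(b)] There is a fibration $f\colon M\to B$ whose general fiber is bimeromorphic to a torus, and the local system $R^1f_*\Q$ on the smooth locus extends to $B$.
\item[(c)] There is a bimeromorphic morphism from $M$ onto a normal compact K\"ahler variety, such that the pullback of some K\"ahler class is orthogonal to all Hodge classes in $H_2(M,\Q)$.
\end{enumerate}
By flattening, a variety in the class $\mathcal C$ fibered over a projective variety with Moishezon general fiber is bimeromorphic to a manifold of type (a).

\begin{pro}\label{models}
Every compact K\"ahler manifold has a cover $X$ admitting a morphism $X\to M_1\times\dots\times M_r$ with property {\rm(M)}, where each $M_i$ is of type {\rm(a)}, {\rm(b)} or {\rm(c)}.
\end{pro}

Statements of this kind go back to Fujiki \cite{Fu}; see also \cite{Ca5}. Step 4 below is a singular version of Campana's isotriviality theorem \cite{Ca4}.

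\begin{proof}
\emph{Step 1: decomposing a fiber.} On suitable smooth models, the maximal rationally connected fibration is a projective morphism, since all holomorphic $2$-forms come from its base \cite{CH}. This base is not uniruled. It therefore suffices to treat a non-uniruled manifold, and to construct on a cover of it a meromorphic map to $\prod M_i$ which is generically finite onto its image.

Let $X_0\to B$ be the Iitaka fibration of a model given by Theorem~\ref{inputs}(i). By the decomposition theorem \cite[Theorem A]{BGL}, a general fiber $F$ has a quasi-\'etale cover which is a product of a torus, of irreducible Calabi--Yau varieties of dimension at least $3$, and of irreducible symplectic varieties. These three classes are stable under quasi-\'etale covers. By Stein factorization, any further quasi-\'etale cover $\tilde F$ has equidimensional fibrations $\tilde F\to F_i$ onto varieties of these classes, such that $\tilde F\to\prod F_i$ is finite.

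\emph{Step 2: spreading out.} Let $B^\circ\subset B$ be an Artin neighborhood over which the smooth locus $X^\circ$ of $X_0\to B$ is a topological fiber bundle. As $B^\circ$ is aspherical, $\pi_1(X^\circ)$ is an extension of $\pi_1(B^\circ)$ by the finitely generated group $G=\pi_1(F_{\rm reg})$. By countability, a single characteristic subgroup $G'\subset G$ of finite index defines a cover $\tilde F$ as in Step 1 for a non-meager set of fibers.

The group $\pi_1(B^\circ)$ is good in the sense of \cite[I.2.6]{Se}. So $\pi_1(X^\circ)/G'$ has a subgroup of finite index meeting $G/G'$ trivially. The corresponding \'etale cover of $X^\circ$ extends to a finite morphism $X_1\to X_0$ with $X_1$ normal. After Stein factorization, the general fibers of $X_1\to B$ are the varieties $\tilde F$.

Each $F_i$ is the normalization of a component of the cycle space of $\tilde F$. The relative cycle space of $X_1\to B$ has countably many components, all compact. Hence, after a finite base change, there are normal varieties $M_i$ fibered over $B$ and dominant maps $X_1\dto M_i$ which restrict to $\tilde F\to F_i$ for a non-meager set of fibers. The map $X_1\dto\prod M_i$ is generically finite onto its image.

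We now treat each $M=M_i$ separately. In the Calabi--Yau case, the general fiber of a desingularization of $M$ has $h^{2,0}=0$, and we obtain type (a).

\emph{Step 3: tori.} Suppose that the general fiber of $M\to B$ is a torus. After a base change, Lemma~\ref{vhs}(ii) splits its first cohomology as $W'\oplus W''$. The two quotient torus fibrations are compactified by components $M'$, $M''$ of the relative cycle space, and $M\dto M'\times_BM''$ is generically finite. Up to bimeromorphic equivalence, $M'$ is of type (b) and $M''$ is of type (a).

\emph{Step 4: symplectic families.} Suppose that a non-meager set of fibers of $M\to B$ are irreducible symplectic. Let $\tilde M$ be a desingularization. If all holomorphic $2$-forms on $\tilde M$ vanish on the general fiber, then a rational class close to a K\"ahler class is ample on this fiber, and we obtain type (a).

Otherwise, some holomorphic $2$-form $\sigma$ is non-zero on the general fiber. On the smooth locus of $M\to B$, the divisor where $\sigma$ degenerates along the fibers misses a non-meager set of fibers, so it does not dominate $B$. Over a Zariski open subset of $B$, every local holomorphic vector field thus has a unique lift to the smooth locus which is $\sigma$-orthogonal to the fibers. The lift extends to $M$ by normality. Its flow shows that the general fibers are all isomorphic to one variety $S$.

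The graphs of these isomorphisms lie in countably many compact components of a relative Douady space. One of these dominates $B$, and it is generically finite over $B$ because $S$ has no non-zero vector field. After this base change, $M$ is bimeromorphic to $S\times B$.

\emph{Step 5: symplectic varieties.} It remains to treat a non-projective irreducible symplectic variety $S$, of dimension $2m$. Let $\omega$ be a K\"ahler class and $q$ the Beauville--Bogomolov--Fujiki form. By \cite{BL}, $q$ is Lorentzian on $H^{1,1}(S,\R)$ and satisfies the Fujiki relation $x^{2m}=c\,q(x)^m$ with $c>0$. By the projectivity criterion proved there, $q\le0$ on $\NS(S)$.

So there is a $\beta\in H^{1,1}(S,\R)$, orthogonal to $\NS(S)$ and with $q(\beta,\omega)>0$, such that either $q(\beta)>0$, or $q(\beta)=0$ and $\beta$ is rational. This class is orthogonal to all Hodge classes in $H_2(S,\Q)$, in particular to all curves.

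The class $\beta$ is nef. Otherwise, $\beta+t\omega$ would be nef but not K\"ahler for some $t>0$. It would be big by the Fujiki relation, and positive on every curve. The morphism given by Theorem~\ref{inputs}(ii) has Moishezon fibers and would contract no curve. It would then be an isomorphism, which is absurd.

If $q(\beta)>0$, then Theorem~\ref{inputs}(ii) shows that a desingularization of $S$ is of type (c). If $q(\beta)=0$, then by Theorem~\ref{inputs}(iii) the class $\beta$ defines a fibration from a desingularization of $S$ to a projective variety. By the Fujiki relation, the base has dimension $m$, and $\beta^m\sigma\bar\sigma\omega^{m-2}=0$ if $m\ge2$. So the symplectic form $\sigma$ vanishes on the general fiber. This fiber is projective as in Step 4, and we obtain type (a).
\end{proof}

\section{Dual K\"ahler cones under covers}\label{s-covers}

From now on, the letter $T$ denotes a closed positive current of bidimension $(1,1)$, and a dot denotes the intersection of cohomology classes. By the Skoda--El Mir theorem, a closed positive current of finite mass on a Zariski open set extends by zero to a closed current. In particular, $\mathbf 1_AT$ is closed for every analytic subset $A$.

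\subsection{Lifting currents and rational classes}

\begin{lem}\label{pos}
Let $Y$ be a compact K\"ahler manifold, and let $R$ be a closed positive $(1,1)$-current which is smooth on a dense Zariski open set $U$. If $T$ has no mass outside $U$, then $T\cdot R\ge\int_UT\wedge R$.

In particular, if $T\ne0$ has no mass on proper analytic subsets, then $T$ is non-negative on pseudoeffective classes and positive on big classes.
\end{lem}

\begin{proof}
Write $R=\theta+dd^c\varphi$ with $\theta$ smooth. Let $\omega$ be a K\"ahler form. Choose an $\omega$-psh function $\varphi_0$, smooth on $U$ and tending to $-\infty$ along $Y\setminus U$, and put $u=\varphi+\eps\varphi_0$. Let $\chi$ be a smooth convex function, constant near $-\infty$ and equal to the identity on $[0,\infty)$. Then $\chi(u+j)$ is smooth on $Y$, and
$$\theta+dd^c\chi(u+j)\ge\chi'(u+j)R+(1-\chi'(u+j))\theta-\eps\omega .$$
Integrate against $T$, then let $j\to\infty$ and $\eps\to0$. The last assertion follows because a big class contains a K\"ahler current which is smooth on a Zariski open set \cite{DP}.
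\end{proof}

Let $\pi\colon Y'\to Y$ be a surjection of compact K\"ahler manifolds, smooth of relative dimension $e$ over $U$, and let $\omega'$ be a K\"ahler form on $Y'$. Assume that $T$ has no mass outside $U$. Lemma~\ref{pos}, applied to $R=\pi_*\omega'^{\,e+1}$, shows that $\pi^*T\wedge\omega'^{\,e}$ has finite mass on $\pi^{-1}(U)$. We call its extension by zero the \emph{lift} of $T$. The direct image of the lift is a positive multiple of $T$.

We can apply this to an embedded resolution of a subvariety $Y_0$. A current carried by a small enough Zariski open subset of $Y_0$ lifts to a current supported on the strict transform of $Y_0$. By the support theorem, the lift is a current on this desingularization of $Y_0$.

\begin{pro}\label{lift}
Let $\pi\colon X'\to X$ be a cover of a compact K\"ahler manifold. Every rational class $\alpha\in\cK(X)^\vee$ is the direct image of a rational class $\alpha'\in\cK(X')^\vee$. If $\alpha$ is an interior point, then $\alpha'$ can be chosen to be one.
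\end{pro}

\begin{proof}
Passing to an equivariant desingularization of the Galois closure, we may assume that a finite group $\Gamma$ of order $d=\deg\pi$ acts on $X'$ and that $X'/\Gamma\to X$ is bimeromorphic.

Every $T$ on $X$ is the direct image of a closed positive current on $X'$. Indeed, suppose that $T$ is supported on a subvariety $Y_0$. A desingularization of $Y_0$ is dominated by a compact K\"ahler manifold mapping to $X'$. So the part of $T$ carried by a suitable Zariski open subset of $Y_0$ lifts. The remainder lifts by induction on $\dim Y_0$.

Thus $\alpha=\pi_*\gamma$ for a real class $\gamma\in\cK(X')^\vee$. If $\alpha$ is interior, we can take $\gamma$ interior, by lifting $\alpha-\eps\pi_*\omega'^{\,n-1}$ and adding $\eps\omega'^{\,n-1}$. By averaging, we make $\gamma$ invariant under $\Gamma$.

We claim that $\delta=\gamma-\frac1d\pi^*\alpha$ is a real combination of curves contracted by $\pi$. It suffices to show that $\delta\cdot x=0$ for every invariant $x\in H^2(X',\R)$ which vanishes on these curves. The class $d\cdot x-\pi^*\pi_*x$ is zero over the open set where $\pi$ is finite, because $\pi$ is the quotient by $\Gamma$ there. So it is the class of an exceptional $\R$-divisor. This divisor has degree zero on contracted curves, so it is zero by the negativity lemma. Hence $x$ is a pullback, and $\delta\cdot x=0$.

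We can now write $\gamma=\frac1d\pi^*\alpha+\sum a_i[C_i]$ with $C_i$ contracted. Replacing each $a_i$ with a larger rational number gives $\alpha'$.
\end{proof}

\subsection{Generic currents}

\begin{defn}
A current $T\neq0$ on a compact K\"ahler manifold $Y$ is \emph{generic} if it satisfies the following conditions.
\begin{enumerate}
\item[(i)] $T$ has no mass on proper analytic subsets.
\item[(ii)] For every cover $Y'\to Y$ and every non-constant morphism $\rho$ from $Y'$ to a compact K\"ahler manifold $(Q,\omega_Q)$, the lift $T'$ of $T$ satisfies $T'\cdot\rho^*\omega_Q>0$.
\end{enumerate}
\end{defn}

The lift of a generic current to a cover is generic. When we replace $Y$ with a cover, we tacitly replace $T$ with its lift. This preserves any relation $T\cdot x=0$ with $x\in H^2(Y,\R)$.

\begin{lem}\label{generic}
Let $\cF\ne0$ be a closed face of $\cK(X)^\vee$. There exist a desingularization $h\colon Y\to X$ of a subvariety and a generic current $T$ on $Y$ such that $h_*[T]\in\cF$.
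\end{lem}

\begin{proof}
Choose $T_0\ne0$ with class in $\cF$, supported on a subvariety $Y_0$ of the least possible dimension. Since $\cF$ is a face, it contains the class of every closed positive current bounded by a multiple of $T_0$. Hence $T_0$ has no mass on proper analytic subsets of $Y_0$. Let $T$ be its lift to a desingularization $Y$.

Suppose that $T'\cdot\rho^*\omega_Q=0$ for some $\rho$ as in the definition. By the Cauchy--Schwarz inequality, $T'\wedge\rho^*du=0$ for every smooth function $u$ on $Q$, so $(u\circ\rho)T'$ is closed. Fix $z\in\rho(\operatorname{supp}T')$, and choose functions $u_j\ge0$ which are positive at $z$ and whose supports shrink to $z$.

The direct images of $(u_j\circ\rho)T'$ in $X$ are non-zero, and their classes lie in $\cF$. Normalize them to have mass one. A weak limit is a non-zero current with class in $\cF$, supported on the image of $\rho^{-1}(z)$. This contradicts the minimality of $\dim Y_0$.
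\end{proof}

\section{Normal functions}\label{s-nf}

In this section we show that a normal function whose Betti form is orthogonal to a generic current has many torsion loci. We then derive a bigness criterion from these loci.

\subsection{Betti forms}

Let $V$ be a variation of weight $-1$ on $U$, and let $J(V)=V_\R/V_\Z$ be the associated holomorphic family of tori. The flat derivative of a section $\nu$ of $J(V)$ is a closed $1$-form $\eta_\nu$ with values in $V_\R$. The section is a \emph{normal function}, that is, holomorphic and horizontal, if and only if $\eta_\nu(T^{1,0}U)\subset V^{-1,0}$. We also allow rational multiples of normal functions.

The \emph{Betti form} $\beta_\nu=\psi(\eta_\nu\wedge\eta_\nu)$ is a closed semipositive $(1,1)$-form with the same kernel as $\eta_\nu$. Its maximal rank, denoted by $\rk\nu$, is attained on a dense open set. The image $\bar\nu$ of $\nu$ in a quotient variation satisfies $\beta_{\bar\nu}\le\beta_\nu$. We call $\nu$ \emph{submersive} if $\eta_\nu$ takes its values in a subvariation $V_0$ and maps some tangent space onto the fiber of $V_{0,\R}$.

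We recall how normal functions arise from cohomology.
\begin{itemize}
\item If $U$ is compact K\"ahler, the forms $\eta_\nu$ are exactly the harmonic representatives of the rational Hodge classes in $H^1(U,V)$. A $1$-form with values in a variation is harmonic if and only if its components of pure total type are closed; see \cite[\S2]{Zu}. So harmonicity is preserved by holomorphic pullbacks and by flat homomorphisms.
\item If $U$ is quasi-projective and $V$ is polarizable, every rational Hodge class in $H^1(U,V)$ is the class of an admissible normal function. An admissible normal function extends to a smooth compactification of $U$ if $V$ does \cite{Sa2}.
\end{itemize}

In particular, let $W$ be a variation of weight $1$ with a rational polarization $\psi$. Let $K$ be a Hodge structure of weight $2$ with a real polarization, assumed rational in the second case above. A morphism $u\colon K\to H^1(U,W)$ of mixed Hodge structures is a Hodge class in $H^1(U,K^*\otimes W)$, so it defines a normal function $\nu_u$. The class of its Betti form is the trace of the form $(x,y)\mapsto\psi(ux\cup uy)$ with respect to the polarization of $K$.

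\begin{lem}\label{mass}
Let $A^\circ$ be a Zariski open subset of a projective manifold $A$. Let $\nu$ be an admissible normal function on $A^\circ$, and assume that $\psi$ is rational.
\begin{enumerate}
\item[(i)] If $A$ is a curve and $j\colon A^\circ\to A$ is the inclusion, then $[\eta_\nu]$ lies in $H^1(A,j_*V)\subset H^1(A^\circ,V)$, and its self-intersection is $\int_{A^\circ}\beta_\nu$.
\item[(ii)] Suppose that $\lambda\in\NS(A)_\R$ satisfies $\lambda\cdot C=\int_{C\cap A^\circ}\beta_\nu$ for all curves $C$ meeting $A^\circ$. Then the extension of $\beta_\nu$ by zero is a closed positive current of class $\lambda$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) The form $\beta_\nu$ is a multiple of the curvature of Hain's biextension metric, which has logarithmic singularities at the punctures \cite{Pe,BP}. So $\beta_\nu$ has finite mass, which means that $\eta_\nu$ is square integrable. The assertion follows from Zucker's description of $H^1(A,j_*V)$ by $L^2$ forms \cite{Zu}.

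(ii) Let $H$ be very ample, with Fubini--Study form $\omega_H$, and let $a=\dim A$. Averaging over linear sections gives $\int_{A^\circ}\beta_\nu\wedge\omega_H^{a-1}=\lambda\cdot H^{a-1}$. So the extension $R$ exists, and $([R]-\lambda)\cdot H^{a-1}=0$ for all $H$.

The restriction of $[R]$ to $A^\circ$ is rational. Hence $[R]$ is the sum of a rational class and a real combination of boundary divisors, and so $[R]\in\NS(A)_\R$. The Hodge index theorem now gives $[R]=\lambda$.
\end{proof}

\subsection{Submersivity}

The following rank formula is due to Gao \cite{Gao} for abelian schemes, and to Gao and Zhang \cite{GZ} for normal functions. We include their argument in order to obtain the form we need.

\begin{thm}\label{rank}
Let $\nu$ be an admissible normal function with values in a polarizable variation $V$ on a smooth quasi-projective variety $U$. After a finite \'etale base change, there exist a subvariation $V_1\subset V$ of rank $2g_1$ and a dominant rational map $\rho\colon U\dto Q$ with irreducible general fibers, with the following properties. If $\bar\nu$ is the image of $\nu$ in $J(V/V_1)$, then $\eta_{\bar\nu}$ vanishes on the general fibers of $\rho$, and
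$$\rk\bar\nu=\dim Q,\qquad\rk\nu=\dim Q+g_1.$$
\end{thm}

\begin{proof}
The function $\nu$ corresponds to an admissible variation of mixed Hodge structures $0\to V\to E\to\Q\to0$. Let $P$ be its generic Mumford--Tate group, and let $\varphi\colon\tilde U\to\cD$ be its period map. We may assume that the monodromy lies in $P$. We regard the fiber of $V$ as a group of unipotent automorphisms of the fiber of $E$. Since $\nu$ is torsion modulo $V\cap P$, we may also assume that $V$ is the unipotent radical of $P$.

For $F\in\cD$, let $b(F)$ be the unique real lift of $1\in\Q$ lying in $F^0E$. The map $b$ is $P(\R)$-equivariant, and $\eta_\nu=\pm d(b\circ\varphi)$.

Let $N$ be a connected normal $\Q$-subgroup of $P$, and put $V_N=V\cap N$. Since $[N,V]\subset V_N$, the reductive group $N/V_N$ acts unipotently on $E/V_N$, hence trivially. The period map attached to $P/N$ is algebraic onto its image \cite{BBT}. Let $\rho_N\colon U\dto Q_N$ be its Stein factorization. Then $\eta_\nu$ modulo $V_N$ vanishes on the general fibers of $\rho_N$.

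There are countably many such $N$. Choose a Hodge generic point $y$ which is general for every $\rho_N$ and at which $\eta_\nu$ has maximal rank. Let $\cL\subset\tilde U$ be the irreducible component, through a lift $\tilde y$ of $y$, of the level set of $b\circ\varphi$. It is complex analytic of codimension $\rk\nu$. As $y$ is Hodge generic, the smallest weak Mumford--Tate domain containing $\varphi(\cL)$ is $\cD'=N(\R)^+\varphi(\tilde y)$ for some $N$ as above. Put $V_1=V_N$, $\rho=\rho_N$ and $Q=Q_N$.

By the Ax--Schanuel theorem \cite[Theorem 1.1]{GK}, \cite{Ch}, the Zariski closure of the image of $\cL$ in $U\times\cD'$ has dimension at least $\dim\cL+\dim\cD'$. On the other hand, this image lies in the product of a fiber of $\rho$ with a level set of $b$ in $\cD'$. The level set is defined by the algebraic condition that $F^0$ contain a given vector. It has complex codimension $g_1$, because $b$ maps $\cD'$ equivariantly onto a translate of $V_{1,\R}$. Comparing dimensions gives $\rk\nu\ge\dim Q+g_1$. Since $\rk\nu\le\rk\bar\nu+g_1\le\dim Q+g_1$, all these inequalities are equalities.
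\end{proof}

\begin{pro}\label{sub1}
Let $T$ be a generic current on $Y$, and let $p\colon Y\to A$ be a surjection onto a projective manifold. Let $\nu$ be an admissible normal function on a Zariski open subset of $A$, with values in a polarizable variation. Suppose that $\beta_\nu$ extends to a closed positive current $R$ on $A$ with $T\cdot p^*R=0$. Then $\nu$ is submersive.
\end{pro}

\begin{proof}
We must show that $\dim Q=0$ in Theorem~\ref{rank}. Suppose not. After replacing $A$ and $Y$ with covers, we obtain a dominant map $Y\dto Q$. The closed form $\beta_{\bar\nu}$ descends to a closed semipositive form $\beta_Q$ on a Zariski open subset of $Q$, which is positive somewhere.

By flattening, we may choose a smooth projective model $Q$, a modification $\mu\colon Y'\to Y$ and a morphism $\rho'\colon Y'\to Q$ such that every prime divisor of $Y'$ whose image in $Q$ has codimension at least $2$ is $\mu$-exceptional.

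On a Zariski open set we have $\rho'^*\beta_Q\le\mu^*p^*R$. Integrating along the fibers of $\rho'$ against a power of a K\"ahler form shows that $\beta_Q$ has finite mass. Let $R_Q$ be its extension by zero. Since $\beta_Q$ is positive somewhere, the class of $R_Q$ is big \cite{Bo}. So $[R_Q]-\eps[\omega_Q]$ is pseudoeffective for some $\eps>0$.

The current $R_Q$ has no mass on divisors. By \cite{Fa}, the Lelong number of $\rho'^*R_Q$ vanishes over every point where that of $R_Q$ does. So $\rho'^*R_Q$ charges only $\mu$-exceptional divisors, and therefore $\mu_*\rho'^*R_Q\le p^*R$ on all of $Y$. Lemma~\ref{pos} gives
$$0=T\cdot p^*R\ge\eps\,T\cdot\mu_*\rho'^*\omega_Q\ge\eps\,T'\cdot\rho'^*\omega_Q,$$
where $T'$ is the lift of $T$ to $Y'$. This contradicts the genericity of $T$.
\end{proof}

We next remove the algebraicity and polarizability assumptions in the compact case.

\begin{pro}\label{sub2}
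Let $T$ be a generic current on $Y$. Let $\nu$ be a normal function on $Y$, with values in a variation $V$ pulled back from a projective manifold. If $T\cdot\beta_\nu=0$, then $\nu$ is submersive.
\end{pro}

\begin{proof}
After a modification, the algebraic reduction is a fibration $p\colon Y\to A$ onto a projective manifold, and $V$ comes from $A$. Put $\eta=\eta_\nu$.

The smallest flat real subbundle containing the values of $\eta$ is the common kernel of the flat endomorphisms $\phi$ with $\phi\eta=0$. By harmonicity, this condition means $\phi[\eta]=0$, so it defines a rational Hodge substructure of $\Hom(V,V)$. The subbundle is thus a subvariation, and we may assume that it equals $V$.

On a very general fiber $F$ of $p$, the form $\eta$ is harmonic with constant coefficients, so it comes from $\Alb(F)$. The Albanese map of $F$ is surjective, because $F$ is special \cite[Theorem 2.39 and Proposition 5.3]{Ca3}. Hence $\eta$ maps a general tangent space of $F$ onto the image of $H_1(F,\R)$ in $V_\R$. These images form a subvariation $V_1$. It remains to show that the form $\bar\eta$ with values in $\bar V=V/V_1$ is generically surjective.

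The form $\bar\eta$ vanishes on the smooth fibers, so it descends over a Zariski open subset $A^\circ$. Let $\omega$ be a K\"ahler class with $\int_F\omega^{\dim F}=1$, and put
$$\xi=p_*([\bar\eta]\cup\omega^{\dim F})\in H^1(A,\bar V_\R).$$
The classes $p^*\xi$ and $[\bar\eta]$ agree over $A^\circ$. They therefore agree on $Y$, as restriction to a Zariski open set is injective on $H^1$. Since $p^*$ is injective, $\xi$ is a rational Hodge class. So $\bar\eta=p^*\eta_{\bar\nu}$ for a normal function $\bar\nu$ on $A$.

By Lemma~\ref{vhs}(i), there is a polarizable variation $W$ on $A$ with the same local system as $\bar V$. The morphism of Hodge structures
$$\Hom(\bar V,W)\longrightarrow H^1(A,W),\qquad\phi\longmapsto\phi\xi,$$
is injective, because the values of $\bar\eta$ lie in no proper flat subbundle. Hence $\Hom(\bar V,W)$ is polarizable, and so is $\bar V\subset\Hom(\bar V,W)^*\otimes W$.

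Finally, $0\le p^*\beta_{\bar\nu}\le\beta_\nu$. By Proposition~\ref{sub1}, $\bar\nu$ is submersive, necessarily onto all of $\bar V$.
\end{proof}

\subsection{A bigness criterion}

\begin{pro}\label{big}
Let $\nu$ be a submersive normal function on a compact K\"ahler manifold $Y$, and put $\beta=[\beta_\nu]$. Let $\omega$ be a closed semipositive $(1,1)$-form which is positive on a dense open set. Suppose that $D\in H^{1,1}(Y,\R)$ satisfies the following conditions.
\begin{enumerate}
\item[(i)] For every $\delta>0$, the class $D+\delta\omega+s\beta$ is nef for some $s$.
\item[(ii)] $D-\omega$ is nef on every subvariety on which $\beta$ vanishes.
\end{enumerate}
Then $D+s\beta$ is big for some $s$.
\end{pro}

\begin{proof}
Put $m=\dim Y$ and $g=\rk\nu$, so that $\beta^{g+1}=0$. If $g=0$, apply (ii) to $Y$. Assume $g>0$. We first find a constant $c>0$, independent of $\delta$ and $s$, such that
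\begin{equation}\label{lower}
\beta^g\cdot P^{m-g}\ge c\quad\text{whenever }P=D+\delta\omega+s\beta\text{ is nef and }\delta>0.
\end{equation}

After rescaling $\beta$, we may assume that $\nu$ is a section of $J(V)$, where $V$ has rank $2g$, and that $\eta_\nu$ is surjective on a small ball $O$ on which $\omega>0$. Then $V$ has type $(-1,0),(0,-1)$. The flat form $\psi$ and a K\"ahler form $\omega_Y$ on $Y$ therefore add up to a K\"ahler form $\Omega$ on $J(V)$. For every integer $N\ge1$ we have $(N\nu)^*\Omega=N^2\beta_\nu+\omega_Y$.

Fix $a>0$ such that, on the blow-up of the zero section of $J(V)$, the class $a\Omega$ minus the exceptional divisor is K\"ahler. Put $L=a(N^2\beta+\omega_Y)$. Take a desingularization of the blow-up of $Y$ along the zero scheme of $N\nu$, and let $E$ be the pullback of this scheme. On this manifold both $L$ and $L-E$ are nef.

Let $F_1,\dots,F_k$ be the components of the zero scheme which meet $O$. They are generically reduced of codimension $g$. Over the general point of each $F_j$, the divisor $E$ is a $\mathbf P^{g-1}$-bundle, on whose fibers $L-E$ is the hyperplane class. Expanding $L^g-(L-E)^g$ and discarding non-negative terms, we get
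$$L^g\cdot P^{m-g}\ge E\cdot(L-E)^{g-1}\cdot P^{m-g}\ge\sum_jF_j\cdot P^{m-g}.$$

The form $\eta_\nu$ vanishes on $F_j$. So $\beta$ vanishes on $F_j$, and (ii) gives $F_j\cdot P^{m-g}\ge F_j\cdot\omega^{m-g}$. Inside $O$, the union of the $F_j$ is the preimage of $\frac1N\Z^{2g}$ under a fixed submersion $O\to\R^{2g}$. Its $\omega$-volume is thus at least $c'N^{2g}$ for large $N$, with $c'>0$ fixed. Dividing by $N^{2g}$ and letting $N\to\infty$ proves \eqref{lower} with $c=c'/a^g$.

Now fix $0<\delta\le1$ and a nef class $P$ as above. As $t\to\infty$,
$$(P+t\beta)^m\ge c\,t^g,\qquad(P+t\beta)^{m-1}\cdot\omega\le Ct^g+O(t^{g-1}).$$
Here $C$ can be chosen independent of $\delta$ and $s$. Indeed, the coefficient of $t^g$ is $\binom{m-1}{g}\beta^g\cdot(D+\delta\omega)^{m-g-1}\cdot\omega$ if $g<m$, and zero if $g=m$.

Choose $\delta$ with $m\delta C<c$. For large $t$ we then have $(P+t\beta)^m>m(P+t\beta)^{m-1}\cdot\delta\omega$. By Popovici's theorem \cite{Po}, a difference $P_1-P_2$ of nef classes is big as soon as $P_1^m>mP_1^{m-1}\cdot P_2$. Hence $P+t\beta-\delta\omega=D+(s+t)\beta$ is big.
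\end{proof}

\section{Torus fibrations and symplectic varieties}\label{s-tori}

A \emph{Betti class} on a compact K\"ahler manifold is the class of the Betti form of a normal function with values in a variation pulled back from a projective manifold. Betti classes are stable under pullbacks and sums. The nef classes we have to construct are the following.

\begin{defn}
A nef class $\beta$ on a compact K\"ahler manifold $M$ is \emph{adapted} if it has two properties.
\begin{enumerate}
\item[(A1)] Every subvariety on which $\beta$ vanishes is Moishezon.
\item[(A2)] If $h\colon Y\to M$ is a morphism and $Y$ carries a generic current $T$ with $T\cdot h^*\beta=0$, then $h^*\beta$ becomes a Betti class on some cover of $Y$.
\end{enumerate}
\end{defn}

\begin{pro}\label{typebc}
Let $M$ be of type {\rm(b)} or {\rm(c)}, and let $\alpha\in\cK(M)^\vee$ be rational. Then $\alpha\cdot\beta=0$ for some adapted class $\beta$.
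\end{pro}

In type (b), the argument is a version of Lin's theorem for an Albanese map with coefficients in a variation.

\begin{proof}[Proof for type {\rm(c)}]
Let $M\to\bar M$ be the given morphism and $\beta$ the given pullback of a K\"ahler class. Then $\alpha\cdot\beta=0$. A subvariety on which $\beta$ vanishes is contracted to a point, so it is Moishezon by property (M).

Let $h$ and $T$ be as in (A2). Suppose that the image of $Y$ in $\bar M$ is not a point. On a modification of $Y$, the class $h^*\beta$ is then the pullback of a big class under a surjection onto a desingularization of this image. Lemma~\ref{pos} and genericity give $T\cdot h^*\beta>0$, a contradiction. So $h^*\beta=0$, which is a Betti class.
\end{proof}

\begin{proof}[Proof for type {\rm(b)}]
By Lemma~\ref{vhs}(i) and a Tate twist, the local system of the groups $H_1(M_b,\Q)$ underlies a variation $W$ on $B$ of type $(1,0),(0,1)$, with a rational polarization $\psi$. Put $H=H^1(M,f^*W)$, a Hodge structure of weight $2$.

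Let $x$ be a harmonic form in $H^{p,q}$. It is the sum of a $(1,0)$-form with values in $W^{p-1,q}$ and a $(0,1)$-form with values in $W^{p,q-1}$. So $\psi(x\wedge\bar x)$ is a semidefinite $(1,1)$-form, whose sign alternates with $p$. Since $\alpha$ is rational and lies in $\cK(M)^\vee$, the form $\alpha\cdot\psi(x\cup y)$ is a semi-polarization of $H$.

Let $K$ be its kernel, equipped with any real polarization. Let $\beta$ be the Betti class defined by the inclusion $K\to H$. Then $\alpha\cdot\beta=0$, and (A2) is clear.

To prove (A1), consider the normal function defined by the identity of $H$. It is a holomorphic map
$$\nu\colon M\longrightarrow J(H^*\otimes W)$$
to a family of tori over $B$. We claim that $\nu$ is generically finite onto its image. It suffices to show that the identity of $W$, viewed as an invariant element of $H^1(M_b,\Q)\otimes W_b$, is the restriction of an element of $H$.

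Let $\mathcal J\to B$ be the abelian scheme with first cohomology $W$. By the global invariant cycle theorem, this element lifts to $H^2(M\times_B\mathcal J,\Q)$. Multiplication by $2$ on $\mathcal J$ acts on this group, and its eigenspace for the eigenvalue $2$ is $H$. Projecting to this eigenspace proves the claim.

Now let $F\subset M$ be a subvariety on which $\beta$ vanishes. The Betti form representing $\beta$ is semipositive, so it is zero on $F$. Thus $\eta_\nu|_F$ takes its values in $(H/K)^*\otimes W$, which is polarizable.

Let $\hat F$ be a desingularization of $\nu(F)$. The map $\hat F\to J(H^*\otimes W)$ is a normal function whose derivative takes its values in the same subvariation. Form its Betti form with a rational polarization of this subvariation, and add the pullback of a rational K\"ahler form of $B$. The sum is semipositive and has a rational class. It is positive wherever $\hat F\to J(H^*\otimes W)$ is an immersion, so its class is big \cite{DP}. Hence $\nu(F)$ is Moishezon, and so is $F$, because $\nu$ has property (M).
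\end{proof}

\section{Fibrations with projective fibers}\label{s-proj}

This section treats the remaining type, where the fibers may degenerate.

\begin{pro}\label{typea}
Let $M$ be of type {\rm(a)}, and let $\alpha\in\cK(M)^\vee$ be rational. Then $\alpha\cdot\beta=0$ for some adapted class $\beta$.
\end{pro}

Let $M\to Z\subset M_0\times B$ be as in the definition, and let $f\colon M\to B$ be the induced fibration, of relative dimension $g$. If $g=0$, we take $\beta=0$. Assume $g>0$. By flatness and \cite[Corollaire 2]{Ca2}, the components of all fibers of $Z\to B$ are Moishezon. We omit pullbacks from $M_0\times B$ in the notation.

\subsection{Construction of the class}

Let $H=H^2(M_0\times B,\Q)$, and let $H_0\subset H$ consist of the classes vanishing on every component of every fiber of $Z\to B$. Finitely many components suffice to define $H_0$, so $H/H_0$ is polarizable. Let $L\subset H_0$ be the smallest rational Hodge substructure containing $H_0^{2,0}$. Every quotient of $L$ is generated, as a Hodge structure, by its $(2,0)$-part.

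Let $\omega$ be a K\"ahler class on $M_0\times B$. Its projection to the real span of the Hodge classes of $H/H_0$ has the same degree as $\omega$ on all curves in the fibers of $Z$. Approximating this projection, we find $\theta\in H$ of type $(1,1)$ modulo $H_0$, with $\theta\cdot C\ge\frac12\omega\cdot C$ for all such curves $C$. By Kleiman's criterion and \cite{BDPP}, $\theta$ is nef and big on every component of every fiber. We write
$$\theta=\theta^{1,1}+t\ \text{ with }t\in L_\R,\qquad v=f_*\theta^g\in\Q_{>0}.$$
For $c\in H_2(B,\R)$ and $x,y\in L$, we put
$$Q_c(x,y)=c\cdot f_*(x\,y\,\theta^{g-1}).$$

Let $A\to B$ be a morphism from a projective manifold. By flatness, all components of $Z\times_BA$ dominate $A$. Let $\tilde Z_j$ be their desingularizations and $m_j$ their multiplicities. Over a small enough Zariski open set $A^\circ$, the first cohomology groups of the fibers of the $\tilde Z_j$ add up to a variation $W_A$, polarized by the classes $m_j\theta^{g-1}$. The Leray spectral sequence gives a map
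$$u_A\colon L\longrightarrow H^1(A^\circ,W_A).$$
This construction commutes with restriction to curves meeting $A^\circ$.

Suppose that $A=C$ is a curve. Since $H^2(\tilde Z_j,\Q)$ is pure, a class in $L$ vanishes on each entire fiber of $\tilde Z_j\to C$, not only on its desingularized components. So $L$ maps to the first step of the Leray filtration. This has two consequences.
\begin{itemize}
\item The product of any three elements of $L$ vanishes on $\tilde Z_j$.
\item The map $u_C$ is a morphism of Hodge structures to $H^1(C,j_*W_C)$, and $Q_C$ is the pullback of the polarization of this group; see \cite[\S15]{Zu} and \cite{Sa1}. Thus $Q_C$ is a semi-polarization with kernel $\ker u_C$.
\end{itemize}

Let $L_0$ be the common kernel of all the $Q_C$. Then $L/L_0$ is polarizable. For general $A$, the restriction of $H^1(A^\circ,W_A)$ to a general complete intersection curve is injective. Hence $u_A$ is a morphism of mixed Hodge structures, and it vanishes on $L_0$.

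Put $c=f_*\alpha$. Since $B$ is projective, $c\in\NE(B)$. So $Q_c$ is a semi-polarization of $L/L_0$. Let $K\subset L/L_0$ be its kernel, and fix a rational polarization of $K$. We define $\lambda\in\NS(B)_\Q$ by its degrees on curves:
$$\lambda\cdot C=\tr(Q_C|_K).$$
The class $\lambda$ is nef, and $\lambda\cdot c=0$. Moreover, $\lambda\cdot C=0$ if and only if $u_C(K)=0$. We set $\beta=f^*\lambda$, so that $\alpha\cdot\beta=0$.

\subsection{Subvarieties on which the class vanishes}

The next lemma uses $\alpha$ to correct the relative polarization $\theta$.

\begin{lem}\label{correct}
There is an $x_0\in L$ such that the $(2,0)$-part of $\theta-x_0$ maps to $K^{2,0}$ modulo $L_0$.
\end{lem}

\begin{proof}
We first show that every $y\in L_0$ becomes on $M$ the pullback of a class on $B$. Since $u_B(y)=0$, this holds over $B^\circ$. So $y-\frac1vf^*f_*(y\theta^g)$ is the class of a $\Q$-divisor $E$ which does not dominate $B$. This class vanishes on all components of the fibers of $f$.

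Zariski's lemma, applied over a general curve of $B$, gives $E=f^*E_B+E'$, where $f(E')$ has codimension at least $2$. By flatness, $E'$ is exceptional over $Z$. Its class comes from $M_0\times B$, so $E'=0$ by the negativity lemma. This proves the assertion.

It follows that the rational linear form
$$\phi(y)=c\cdot f_*(y\,\theta^g)-v\,\alpha\cdot y$$
on $L$ vanishes on $L_0$. Let $y\in L^{2,0}$. For reasons of type, $\alpha\cdot y=0$ and $c\cdot f_*(y(\theta-t)^g)=0$. In the expansion of the latter, the terms divisible by $yt^2$ vanish, since $c$ is a linear combination of curves. Therefore
$$\phi(y)=g\,Q_c(t,y)\quad\text{for all }y\in L^{2,0}.$$

In particular, $\phi$ vanishes on $K^{2,0}$, so the kernel of $\phi|_K$ is a Hodge substructure containing $K^{2,0}$. Now $K$ is a direct summand of $L/L_0$, hence a quotient of $L$. Thus $\phi|_K=0$, and $\phi=g\,Q_c(x_0,\cdot)$ for some $x_0\in L$. Then $t-x_0$ is $Q_c$-orthogonal to $L^{2,0}$ and, by conjugation, to $L^{0,2}$. This proves the lemma.
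\end{proof}

\begin{proof}[Proof of property {\rm(A1)}]
Let $C\to B$ be a curve with $\lambda\cdot C=0$. By Lemma~\ref{correct}, $u_C$ kills the $(2,0)$-part of $\theta-x_0$. On each $\tilde Z_j$, this part is then a combination of vertical divisors, so it is zero for reasons of type. Thus $\theta-x_0$ is a rational $(1,1)$-class on $\tilde Z_j$ which is big on the general fiber over $C$. Hence $\tilde Z_j$ is Moishezon.

Suppose that $\beta$ vanishes on a subvariety $F\subset M$. By the above and property (M), the preimage in $F$ of any point or curve of $f(F)$ has Moishezon components. The base of the Stein factorization of $F\to f(F)$ is projective, so any two of its points lie on a connected curve. Hence any two points of $F$ lie on a connected union of Moishezon varieties. By Campana's criterion, $F$ is Moishezon.
\end{proof}

\subsection{Comparison with a Betti form}

\begin{proof}[Proof of property {\rm(A2)}]
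Let $h\colon Y\to M$ and $T$ be as in (A2). After replacing $Y$ with a cover, we can factor $Y\to B$ through a surjection onto a projective manifold $A$. We can also arrange that $A\setminus A^\circ$ has normal crossings and that $W_A$ has unipotent local monodromies.

Let $\nu$ be the admissible normal function on $A^\circ$ defined by $u_A|_K$. By Lemma~\ref{mass}(i), every curve $C$ meeting $A^\circ$ satisfies
$$\int_{C\cap A^\circ}\beta_\nu=\tr(Q_C|_K)=\lambda\cdot C.$$
By Lemma~\ref{mass}(ii), the extension of $\beta_\nu$ by zero represents the pullback of $\lambda$ to $A$. Proposition~\ref{sub1} shows that $\nu$ is submersive. So $\eta_\nu$ takes its values in a subvariation $V\subset K^*\otimes W_A$ of type $(-1,0),(0,-1)$.

Write $W_A=W'\oplus W''$ as in Lemma~\ref{vhs}(ii). Evaluation gives a morphism of Hodge structures $K\to\Hom(V,W'')$. An element of type $(2,0)$ of the target maps $V^{-1,0}$ to $(W'')^{1,0}$ and kills $V^{0,-1}$. Its image is a flat subbundle of $(W'')^{1,0}$, hence is zero. So the morphism vanishes on $K^{2,0}$, and therefore on $K$.

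Thus $\eta_\nu$ takes its values in $K^*\otimes W'$, which extends to $A$. The corresponding component of $\nu$ extends to a normal function on $A$, whose Betti form represents the pullback of $\lambda$. Hence $h^*\beta$ is a Betti class. This completes the proof of Proposition~\ref{typea}.
\end{proof}

\section{Proofs of Theorem~\ref{main} and Corollary~\ref{cor}}\label{s-proof}

Let $\cA(X)\subset\cK(X)^\vee$ be the closed convex cone generated by the images of the cones $\cK(F)^\vee$, for all morphisms $F\to X$ from projective manifolds.

\begin{pro}\label{face}
If $\beta$ is an adapted class on $X$, then $\cK(X)^\vee\cap\beta^\perp\subset\cA(X)$.
\end{pro}

\begin{proof}
Put $\cF_0=\cK(X)^\vee\cap\beta^\perp$ and $\cA_0=\cA(X)\cap\beta^\perp$, and suppose that $\cA_0\ne\cF_0$. Fix a K\"ahler form $\omega$. The slice $\{\omega=1\}$ of $\cK(X)^\vee$ is compact. Choose a linear form separating a point of $\cF_0$ from $\cA_0$ in this slice, add a multiple of $\omega$, and rescale. We obtain a class $D\in H^{1,1}(X,\R)$ such that
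$$D\ge0\text{ on }\cF_0,\qquad D\ge\omega\text{ on }\cA_0,\qquad\cF:=\cF_0\cap D^\perp\ne0.$$

For every $\delta>0$, the class $D+\delta\omega$ is positive on $\cF_0\setminus\{0\}$. By compactness, $D+\delta\omega+s\beta$ is nef for large $s$. If $\beta$ vanishes on a subvariety, then by (A1) its desingularization $F$ is projective, and $\cK(F)^\vee$ maps into $\cA_0$. So $D-\omega$ is nef on this subvariety.

The cone $\cF$ is a closed face of $\cK(X)^\vee$. Let $h\colon Y\to X$ and $T$ be given by Lemma~\ref{generic}, so that $T\cdot h^*\beta=T\cdot h^*D=0$. Replace $Y$ with a cover as in (A2). By Proposition~\ref{sub2}, $h^*\beta$ is the class of the Betti form of a submersive normal function.

By the previous paragraph, $h^*D$ and $h^*\omega$ satisfy the hypotheses of Proposition~\ref{big}. Hence $h^*(D+s\beta)$ is big for some $s$. Its intersection with $T$ is zero, which contradicts Lemma~\ref{pos}.
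\end{proof}

\begin{lem}\label{alg}
Every rational class in $\cA(X)$ lies in $\NE(X)$.
\end{lem}

\begin{proof}
Let $P\subset H_2(X,\Q)$ be the sum of the images of the groups $H_2(F,\Q)$, for all morphisms $F\to X$ from projective manifolds. It is a polarizable Hodge structure, and $\cA(X)\subset P_\R$. On polarizable Hodge structures there is a functorial projection $\Pi$ onto the Hodge classes.

Let $F$ be projective and $\gamma\in\cK(F)^\vee$. Then $\Pi\gamma$ is a real combination of curves, and it is non-negative on ample classes. By Kleiman's criterion, $\Pi\gamma\in\NE(F)$. It follows that $\Pi(\cA(X))\subset\NE(X)$. A rational class in $\cA(X)$ is a Hodge class, so it is fixed by $\Pi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $\alpha\in\cK(X)^\vee$ be rational. Both conclusions descend along covers. By Propositions~\ref{models} and~\ref{lift}, we may therefore assume that there is a morphism $(p_i)\colon X\to\prod M_i$ with property (M), where each $M_i$ is of type (a), (b) or (c).

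Propositions~\ref{typebc} and~\ref{typea} provide adapted classes $\beta_i$ on $M_i$ with $p_{i*}\alpha\cdot\beta_i=0$. Put $\beta=\sum p_i^*\beta_i$. It is nef, and $\alpha\cdot\beta=0$.

We check that $\beta$ is adapted. If $\beta$ vanishes on a subvariety $F$, then so does each of the nef classes $p_i^*\beta_i$. So all the $p_i(F)$ are Moishezon, and $F$ is Moishezon by property (M). This proves (A1). Similarly, a generic current orthogonal to $h^*\beta$ is orthogonal to each $h^*p_i^*\beta_i$. These classes become Betti classes on a common cover, and so does their sum. This proves (A2).

Proposition~\ref{face} and Lemma~\ref{alg} now give $\alpha\in\NE(X)$.

If $\alpha$ is an interior point of $\cK(X)^\vee$, then $\alpha\cdot\beta=0$ forces $\beta=0$. By (A1), $X$ is Moishezon. Being K\"ahler, it is projective.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
The real span of the curve classes is closed and defined over $\Q$. So (i) follows from Theorem~\ref{main}, and (ii) follows from (i).

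For (iii), let $I\subset H^{1,0}(X)$ be the space of forms vanishing on all curves. The abelian subvariety in question has dimension $\dim H^{1,0}(X)/I$. By (i), $I$ lies in the kernel of the Hermitian form attached to any rational $\alpha\in\cK(X)^\vee$. Finitely many curves suffice to define $I$, and the form attached to their sum has kernel exactly $I$.
\end{proof}

\section{Real classes in the dual K\"ahler cone}\label{s-real}

We end by showing that Theorem~\ref{main} does not extend to the real span of the Hodge classes.

\begin{pro}\label{example}
There is a four-dimensional complex torus $X$ without curves such that $\cK(X)^\vee$ contains a non-zero real combination of rational Hodge classes.
\end{pro}

\begin{proof}
Let $k=\Q(\sqrt2)$, and let $V=k^4$ with its standard $k$-bilinear symplectic form. The two embeddings of $k$ give a splitting $V\otimes_\Q\R=V_1\oplus V_2$ into symplectic spaces. Let $\alpha_i\in\bigwedge^2V_i$ be the bivector dual to the symplectic form. The rational points of the plane spanned by $\alpha_1$ and $\alpha_2$ are the classes $a\alpha_1+a'\alpha_2$, where $a\in k$ and $a'$ is its conjugate.

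Choose complex structures $J_i\in\mathrm{Sp}(V_i)$ for which $\alpha_1$ is positive and $\alpha_2$ has signature $(1,1)$. Let $X$ be the quotient of $(V_1\oplus V_2,J_1\oplus J_2)$ by a lattice in $V$. Then $\alpha_1$ lies in $\cK(X)^\vee$ and is a real combination of rational Hodge classes.

Take $(J_1,J_2)$ very general in its conjugacy class. A rational Hodge class is then invariant under all conjugates of the circle $\exp(t(J_1\oplus J_2))$. These conjugates generate $\mathrm{Sp}(V_1)\times\mathrm{Sp}(V_2)$. So the non-zero Hodge classes in $H_2(X,\Q)$ are the $a\alpha_1+a'\alpha_2$ with $a\ne0$. They are all indefinite, and therefore $X$ contains no curve.
\end{proof}

The class $\alpha_1$ is represented by a translation-invariant semipositive form, so it is a limit of cubes of K\"ahler classes. The example thus gives a negative answer to \cite[Question 1.12]{Lin} on the movable cone, even if connecting families are replaced there by arbitrary curves.

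\end{document}
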